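\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\HH}{\mathbb H}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\MM}{\mathcal M}
\newcommand{\TT}{\mathcal T}
\newcommand{\Sec}{\mathcal S}
\newcommand{\EE}{\mathcal E}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\PSL}{\operatorname{PSL}}
\newcommand{\PGL}{\operatorname{PGL}}
\newcommand{\Mod}{\operatorname{Mod}}
\newcommand{\Hg}{\operatorname{Hg}}
\newcommand{\ME}{\operatorname{ME}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\hgt}{\operatorname{ht}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\sm}{\smallsetminus}
\newcommand{\til}{\widetilde}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

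\title[Lattice surfaces of unbounded genus]{Finiteness results for lattice surfaces of unbounded genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\Gamma$ be a lattice commensurable to the Veech group of a flat surface of any genus. Deleting the cone points of $\HH/\Gamma$ leaves a Riemann surface of some genus $h$ with $n$ punctures. We prove that the points of $\MM_{h,n}$ obtained in this way lie on a projective subvariety. Thus they are finite in number when $h\le 1$, and each signature of genus zero or one is attained by only finitely many lattice Veech groups. For every $h$, the shortest closed geodesic of $\HH/\Gamma$ is bounded below in terms of the area alone. The same results hold for all non-uniform lattices with a modular embedding. No bound on the degree of the trace field is assumed.
\end{abstract}

\maketitle

\section{Introduction}

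This paper concerns the Fuchsian groups attached to flat surfaces, by which we mean compact translation or half-translation surfaces. The derivatives of the orientation-preserving affine automorphisms of a flat surface $M$ form a discrete subgroup $\Gamma_M$ of $\PSL(2,\R)$, the {\em Veech group}. If $\Gamma_M$ is a lattice it is non-uniform \cite{Veech}, and $\HH/\Gamma_M$ is a {\em Teichm\"uller curve}. One would like to know which lattices occur.

Smillie and Weiss \cite[Cor.~1.4]{SW}, and independently McMullen \cite{McRigid}, showed that only finitely many occur once both the area of $\HH/\Gamma_M$ and the genus of $M$ are bounded. The second bound cannot simply be dropped, since infinitely many triangle groups are Veech groups \cite{Veech,BM}. But it is a hypothesis on $M$ and not on the group, so the theorem does not say how many groups of a given signature are Veech groups. Our results involve the group alone.

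For a non-uniform lattice $\Gamma\subset\PSL(2,\R)$, let $C_\Gamma$ be the complement of the cone points in $\HH/\Gamma$. We say that $\Gamma$ has {\em type} $(h,n)$ if $C_\Gamma$ has genus $h$ and $n$ punctures. The {\em signature} $(h;m_1,\dots,m_n)$ also records the orders $m_i\in\{2,3,\dots,\infty\}$ at the punctures. The Riemann surface $C_\Gamma$ and these orders determine $\Gamma$ up to conjugacy. All non-uniform triangle groups have the same $C_\Gamma$.

\begin{thm}\label{thm: finite}
Let $h\in\{0,1\}$ and $n\ge1$. As $\Gamma$ ranges over the lattices of type $(h,n)$ which are commensurable to a Veech group, $C_\Gamma$ ranges over finitely many isomorphism classes. In particular, there are finitely many conjugacy classes of such lattices in each signature $(h;m_1,\dots,m_n)$.
\end{thm}

One must fix $n$, because every algebraic curve over $\bar\Q$ is birational to a Teichm\"uller curve \cite{EM}. The next result has no restriction on $h$.

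\begin{thm}\label{thm: systole}
For every $T>0$ there is $\varepsilon>0$ with the following property. If $\Gamma$ is commensurable to a Veech group and $\HH/\Gamma$ has area at most $T$, then every hyperbolic element of $\Gamma$ has translation length at least $\varepsilon$.
\end{thm}

In other words, pseudo-Anosov maps with dilatation close to $1$ can lie only on Teichm\"uller curves of large area, whatever the genus of the surface on which they act.

We use just one property of Veech groups. Let $\Gamma$ be a non-uniform lattice and $\til\Gamma$ its preimage in $\SL(2,\R)$. We say that $\Gamma$ has a {\em modular embedding} if:
\begin{itemize}
\item the traces of $\til\Gamma$ are algebraic integers;
\item for every $\sigma\in\operatorname{Gal}(\bar\Q/\Q)$ there are a representation $\rho^\sigma:\til\Gamma\to\SL(2,\R)$ with $\tr\rho^\sigma=\sigma\circ\tr$ and a $\rho^\sigma$-equivariant holomorphic map $\HH\to\HH$.
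\end{itemize}
The notion goes back to Cohen and Wolfart \cite{CW}. Lattice Veech groups have this property by work of McMullen \cite{McHilbert} and M\"oller \cite{Moller}. Let $\ME(h,n)\subset\MM_{h,n}$ be the set of all $C_\Gamma$, with any ordering of the punctures, where $\Gamma$ has type $(h,n)$ and has a modular embedding. Both theorems follow from:

\begin{thm}\label{thm: main}
For all $h$ and $n$, the Zariski closure of $\ME(h,n)$ in $\MM_{h,n}$ is projective.
\end{thm}

We also deduce:

\begin{cor}\label{cor: misc}
\begin{itemize}
\item[(i)] For $h\geq 2$, the Zariski closure of $\ME(h,n)$ has dimension at most $h-1$, whatever the value of $n$.
\item[(ii)] For each $a<6\pi$ there are finitely many conjugacy classes of Veech groups of co-area $a$.
\item[(iii)] For each $r$ there are finitely many conjugacy classes of torsion-free lattice Veech groups generated by $r$ parabolic elements.
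\end{itemize}
\end{cor}

We do not prove that $\ME(h,n)$ is finite when $h\ge2$. In that range $\MM_{h,n}$ contains complete curves, and our argument does not exclude them. Our proofs give no explicit bounds.

The closest earlier results are the following. Belolipetsky, Cosac, D\'oria and Teixeira Paula \cite{BCDT} proved a finiteness theorem for semi-arithmetic groups which covers the case where both the co-area and the degree of the trace field are bounded. Baldi and Lam \cite[Thm.~4.5]{BL} showed that there are only four groups with a modular embedding in the signature $(0;\infty,\infty,\infty,\infty)$. The new difficulty here is that the degree may tend to infinity. Integrality and Hodge theory do not by themselves prevent this: Lam and Litt \cite{LL} found rank two local systems of geometric origin, with fixed local monodromy and trace fields of unbounded degree, on every four-punctured sphere.

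Here is an outline of the proof. The Galois conjugates of the character of $\Gamma$ all admit equivariant holomorphic maps on $C_\Gamma$. Conjugates of algebraic integer points of bounded height cannot concentrate on a set of too small a dimension. So, along a sequence of groups, characters with such maps fill an open subset $U$ of the real points of an algebraic variety (\S\ref{sec: galois}). We then consider the locus of complex structures on which every point of $U$ has such a map. For a maximal choice this locus is algebraic. If it is not projective, infinitely many simple closed curves are pinched along it. Their eigenvalues have small height, so their lengths satisfy linear relations, and these contradict the strict convexity of length along a twist (\S\ref{sec: proof}).

Several ingredients have known sources. Deligne \cite{Deligne} bounded traces by the Schwarz lemma, and Engel and Tayou \cite{ET} studied such bounds on degenerating curves. Analyticity of loci like ours is due, for projective families, to Simpson \cite[\S12]{Simpson}. The passage from definability to algebraicity follows Bakker, Klingler and Tsimerman \cite{BKT}. The auxiliary polynomials are in the tradition of Fekete and of Bombieri and Pila \cite{BP}.

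\section{Basics}

This section fixes notation and states the results we quote. The letter $\kappa$ denotes positive constants which may change from line to line. We regard $\bar\Q$ as a subfield of $\C$.

\subsection{Curves and characters}
Let $S$ be an oriented surface of genus $h$ with $n\ge1$ punctures, and let $\Pi$ be its fundamental group, which is free. Since $\MM_{0,3}$ is a point, we assume $3h-3+n\geq 1$ from \S\ref{subsec: sectors} on. A {\em simple curve} is an isotopy class of essential non-peripheral simple closed curves in $S$. We write $\TT$ for Teichm\"uller space, $\Mod$ for the pure mapping class group, and $\MM=\MM_{h,n}=\TT/\Mod$.

Let $X$ be the $\SL(2)$-character variety of $\Pi$, and write $x(\gamma)$ for the value of $x\in X(\C)$ on $\gamma\in\Pi$. We embed $X$ in $\mathbb A^m$ by finitely many trace functions which generate all the others as a ring \cite{CS}, and put $\|x\|=\max(1,|x_1|,\dots,|x_m|)$. The group $\Mod$ acts on $X$ by automorphisms defined over $\Q$.

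Irreducibility of representations is meant over $\C$. The map from irreducible representations to their characters is a principal $\PGL(2)$-bundle. A real irreducible character comes either from $\operatorname{SU}(2)$ or from $\SL(2,\R)$, and both conditions are open. In the second case the representation is unique up to $\PGL(2,\R)$, and can be chosen locally as a real-analytic function of the character. We call a representation, or its character, {\em regular} if it is irreducible and sends no loop around a puncture to $\pm I$. This is a Zariski open condition, defined over $\Q$.

A marking of $C_\Gamma$ by $S$ gives a surjection $\Pi\to\Gamma$, which lifts to $\SL(2,\R)$. If the character of such a lift takes values in the algebraic integers, we call it an {\em integral Fuchsian point}. These points are regular, and $\Mod$ permutes them.

\subsection{Period maps}
Let $C\in\TT$ and let $\rho:\Pi\to\SL(2,\R)$ be irreducible. A {\em period map} is a $\rho$-equivariant holomorphic map $f:\til C\to\HH$ on the universal cover. It is non-constant, as $\rho$ is irreducible, and by the Schwarz lemma it does not increase hyperbolic distances. Let $\Hg(C)\subset X(\R)$ be the set of characters of irreducible representations which have a period map on $C$. Then $\Hg(\psi C)=\psi\Hg(C)$ for $\psi\in\Mod$. If $\Gamma$ has a modular embedding, all Galois conjugates of a corresponding integral Fuchsian point lie in $\Hg(C_\Gamma)$.

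Let $c$ be the positive loop around a puncture and $z$ a local coordinate there. Suppose $A_c$ is a traceless matrix with $\exp(2\pi iA_c)=\pm\rho(c)$. The flat $\PP^1$-bundle of $\rho$ extends over the puncture if we take $z^{-A_c}\cdot\zeta$ as fibre coordinate, where $\zeta$ is the flat coordinate. Doing this at every puncture gives a ruled surface over the compactification $\bar C$.

\begin{prop}\label{prop: section}
Let $\rho$ be regular, with period map $f$.
\begin{itemize}
\item[(i)] At each puncture one of the following holds, with $u$ holomorphic at $z=0$. Either $\rho(c)$ is multiplication by $e^{2\pi i\alpha}$, $0<\alpha<1$, in a disc model of $\HH$, and $f=z^\alpha u(z)$. Or $\rho(c)$ is $\zeta\mapsto\zeta+1$ in an upper half-plane model, and $f=\frac{1}{2\pi i}\log z+u(z)$.
\item[(ii)] Choose $A_c$ so that $z^{A_c}$ is multiplication by $z^\alpha$, respectively translation by $\frac1{2\pi i}\log z$. Then the graph of $f$ extends to a section of the ruled surface with negative self-intersection. Hence $f$ is the only period map for $\rho$ on $C$.
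\end{itemize}
\end{prop}

\begin{proof}
By the Schwarz lemma $\rho(c)$ is not hyperbolic. If it is elliptic, $u=z^{-\alpha}f$ is single-valued and $|u|\le|z|^{-\alpha}$, so $u$ is holomorphic at $0$. If it is parabolic we may take it to be $\zeta\mapsto\zeta\pm1$. Then $e^{2\pi if}$ is a bounded holomorphic function of $z$ with winding number $\pm1$. So the sign is $+$ and the function has a simple zero. This proves (i).

The section is given by $u$ near a puncture. If $N$ is its normal bundle, then $df$ is a holomorphic section of $N$ tensored with the logarithmic canonical bundle. In the frame $dz/z$ it equals $\alpha u+zu'$ or $\frac1{2\pi i}+zu'$. If it has $b$ zeros, then $\deg N=b-(2h-2+n)$. The metric pulled back by $f$ has cone angle $2\pi(j+1)$ at a zero of order $j$ in $C$, cone angle $2\pi(j+\alpha)$ at an elliptic puncture where $df$ vanishes to order $j$, and cusps at the other punctures. By Gauss--Bonnet its area is $2\pi(2h-2+n-b-\sum\alpha)$. This is positive, so $\deg N<0$. Finally, distinct sections $s,s'$ of a ruled surface satisfy $s^2+s'^2=2s\cdot s'\ge0$.
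\end{proof}

\subsection{Modular embeddings}
M\"oller \cite[\S2]{Moller} proved the following; see also \cite{MZ}. Over a finite cover of the Teichm\"uller curve of a translation surface, each Galois conjugate of the standard rank two local system is real and underlies a polarized variation of Hodge structure of weight one. The traces are algebraic integers, since the eigenvalues occur in the action on integral homology. So a finite-index subgroup of the Veech group has a modular embedding.

\begin{prop}\label{prop: veech}
A lattice $\Gamma$ commensurable to a Veech group has a modular embedding.
\end{prop}

\begin{proof}
Passing to the orientation double cover and forgetting marked points can only enlarge a Veech group \cite[\S2.4]{SW}. Hence some normal subgroup $\Gamma_0$ of finite index in $\Gamma$ has a modular embedding. Every element of $\Gamma$ has a power in $\Gamma_0$, so the traces of $\til\Gamma$ are algebraic integers.

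Extend $\sigma$ to an automorphism of $\C$ and apply it to matrix entries, obtaining $\rho:\til\Gamma\to\SL(2,\C)$. After a conjugation, $\rho(\til\Gamma_0)$ is real and has an equivariant holomorphic map $f:\HH\to\HH$. Each $\rho(\gamma)$ normalizes the real span of $\rho(\til\Gamma_0)$, which is the algebra of all real matrices, so it acts as an element of $\PGL(2,\R)$. Thus $f_\gamma=\rho(\gamma)^{-1}\circ f\circ\gamma$ is a $\Gamma_0$-equivariant holomorphic map to the upper or the lower half-plane. Proposition \ref{prop: section}(i), applied at a cusp to $f$ and $-f_\gamma$, excludes the lower half-plane. Then $f_\gamma=f$ by Proposition \ref{prop: section}(ii).
\end{proof}

\subsection{Sectors}\label{subsec: sectors}
We use the standard local description of the Deligne--Mumford compactification $\bar\MM$ \cite[Ch.~XI--XII]{ACG}. A stable pointed curve with $r$ nodes has a Kuranishi family $\mathcal C\to\Delta$ over a polydisc with coordinates $(t,s)$, where $t=(t_1,\dots,t_r)$. Near the $i$th node the total space is $\{z_iw_i=t_i,\ |z_i|,|w_i|<2\}$. These sets are disjoint from each other and from the marked points. The $i$th {\em neck} is the subset $|z_i|,|w_i|<1$.

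Write $t_i=e^{2\pi i\tau_i}$. A choice of marking defines a local biholomorphism $(\tau,s)\mapsto C_{(\tau,s)}\in\TT$, under which the core of the $i$th neck is a fixed simple curve $\delta_i$. Take a concentric polydisc $\Delta'\Subset\Delta$ on which $|t_i|<1/8$. The corresponding {\em sector} is
$$\{(\tau,s): |\re\tau_i|<1\text{ for all }i,\ (t,s)\in\Delta'\}.$$
Since $\bar\MM$ is compact, the images of finitely many sectors cover $\MM$. We fix such sectors, and let $\Sec$ be their disjoint union and $\mu:\Sec\to\TT$ the map $p\mapsto C_p$. The $\Mod$-translates of the open set $\mu(\Sec)$ cover $\TT$.

In the hyperbolic metric of the $i$th neck, the core has length $\pi/\im\tau_i$. So if $\rho$ has a period map on $C_{(\tau,s)}$, then
\begin{equation}\label{eq: schwarz}
\text{the translation length of $\rho(\delta_i)$ is at most }\pi/\im\tau_i .
\end{equation}

\subsection{Definable sets}
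{\em Definable} means definable in the o-minimal structure $\R_{\rm an,exp}$. The map $\Sec\to\MM$ is definable. We need four facts.
\begin{itemize}
\item[(D1)] A definable set of dimension $d$ is a finite union of real-analytic submanifolds of dimension at most $d$ \cite{DM}.
\item[(D2)] A Hausdorff limit of members of a bounded definable family of compact sets of dimension at most $d$ is definable, of dimension at most $d$ \cite{vdD,LS}.
\item[(D3)] A definable complex analytic set has finitely many irreducible components, each definable. Indeed, they are the closures of the connected components of its regular locus, which is definable.
\item[(D4)] A closed complex analytic definable subset of a quasi-projective variety is algebraic \cite{PS}.
\end{itemize}

\subsection{Generic sequences and heights}
A sequence in an irreducible variety is {\em generic} if each proper closed subvariety contains only finitely many of its terms. For subvarieties of $X$, both ``irreducible'' and ``closed'' are meant over $\Q$. For subvarieties of $\MM$ they are meant over $\C$. By Noetherianity, every sequence has a subsequence which is generic in some irreducible subvariety.

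\begin{lem}\label{lem: generic}
If $A_1,A_2,\dots$ are Zariski dense subsets of an irreducible subvariety $V\subset\MM$, there is a generic sequence in $V$ with $j$th term $a_j\in A_j$.
\end{lem}

\begin{proof}
Embed $V$ in a projective space. For each $D\le j$ and each subset of $\{a_1,\dots,a_{j-1}\}$, pick a form of degree $D$ vanishing on that subset but not on $V$, if there is one. Choose $a_j$ off the zero sets of these finitely many forms. Along any subsequence, the dimension of the space of degree $D$ forms on $V$ vanishing at the terms then drops to zero.
\end{proof}

For $x\in X(\bar\Q)$, let $\nu_x$ be the uniform probability measure on the Galois orbit of $x$. Let $\hgt$ be the absolute logarithmic Weil height. We write $\lambda_\gamma(x)$ for a root of $\lambda+\lambda^{-1}=x(\gamma)$ with $|\lambda|\geq 1$. If $x(\gamma)$ is an algebraic integer, then
\begin{equation}\label{eq: height}
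\hgt(\lambda_\gamma(x))=\frac12\int\log|\lambda_\gamma(y)|\,d\nu_x(y).
\end{equation}
The integrand is at most $\kappa_\gamma(1+\log\|y\|)$. We will use two theorems on small heights.
\begin{itemize}
\item[(H1)] (Bilu \cite{Bilu}) If $\lambda_j\in\bar\Q^*$ are not roots of unity and $\hgt(\lambda_j)\to0$, their Galois orbits become equidistributed on the unit circle.
\item[(H2)] (Zhang \cite{Zhang}) If an irreducible $\bar\Q$-subvariety of $\mathbb G_m^d$ contains a generic sequence all of whose coordinates have height tending to $0$, it is the translate of a subtorus by a torsion point.
\end{itemize}

\section{Some hyperbolic geometry}

As a neck grows long, the Schwarz lemma no longer bounds the traces of curves which cross it. The first proposition says that these traces can be large only when the core of the neck has trace close to $\pm2$.

\begin{prop}\label{prop: size}
There is $\kappa$ such that for all $p=(\tau,s)\in\Sec$ and $x\in\Hg(C_p)$,
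$$\log\|x\|\le\kappa+\kappa\sum_i\min\Big(\im\tau_i,\ \log^+\frac1{|x(\delta_i)^2-4|}\Big).$$
\end{prop}

\begin{proof}
Let $\rho$ and $f$ be a representation and period map for $x$. Each coordinate of $x$ is the trace of a loop made of a bounded number of paths of two kinds. Those of the first kind stay away from the nodes and punctures and have bounded hyperbolic length. Those of the second kind cross a neck from $|z|=1/2$ to $|w|=1/2$, with bounded variation of $\arg z$; here we use $|\re\tau_i|<1$. It is enough to bound $d(f(a),f(b))$, where $a,b$ are the endpoints of a lifted path of the second kind.

On $2|t|\le|z|\le1/2$ the hyperbolic metric is at most $\kappa|dz/z|$. This gives the bound $\kappa(1+\im\tau)$. It also shows that $g=\rho(\delta)$ moves $f(a)$ and $f(b)$ a bounded distance. Suppose $e=|\tr(g)^2-4|\neq0$. A point at distance $R$ from the fixed point, respectively the axis, of $g$ is moved a distance $d$, where $2\sinh(d/2)$ equals $\sqrt e\sinh R$, respectively $\sqrt e\cosh R$. So $f(a)$ and $f(b)$ are within $\kappa+\log^+(1/e)$ of the fixed point or the axis. This settles the elliptic case.

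If $g$ is hyperbolic, write $g(\zeta)=e^\ell\zeta$. The function $\log f-\frac{\ell}{2\pi i}\log z$ is single-valued and holomorphic on the neck, so its mean is the same on all circles $|z|=\text{const}$. Taking real parts, $\log|f|$ has the same mean on the two arcs $|z|=1/2$ and $|z|=2|t|$, $0\le\arg z\le2\pi$. Hence the arcs contain points $a'$ and $b'$ with $|f(a')|=|f(b')|$, so that $f(a')$ and $f(b')$ have the same projection to the axis. As $a',b'$ are at bounded distance from $a,b$, the bound follows.
\end{proof}

We recall a standard fact about the orbifold $\HH/\Gamma$ (see \cite[Ch.~13]{Thurston}). A simple curve in $C_\Gamma$ is isotopic either to a simple closed geodesic of the orbifold, or to the boundary of a thin neighborhood of a geodesic segment joining two cone points of order two. Distinct disjoint simple curves give disjoint geodesics. In particular, $x(\gamma)^2>4$ for every integral Fuchsian point $x$ and every simple curve $\gamma$.

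\begin{prop}\label{prop: convex}
Let $\varphi$ be a product of positive powers of the Dehn twists in disjoint simple curves $\beta_1,\dots,\beta_r$, and let $\gamma$ be a simple curve which crosses some $\beta_i$. For every integral Fuchsian point $x$, the function $l\mapsto\log|\lambda_{\varphi^l\gamma}(x)|$ is strictly convex on $\Z$.
\end{prop}

\begin{proof}
The geodesics of the $\beta_i$ lift to a $\Gamma$-invariant family of disjoint lines in $\HH$. Changing the marking by $\varphi^l$ has the same effect as the time $l$ earthquake along these lines, with fixed weights all of one sign. The geodesic of $\gamma$ meets that of some $\beta_i$ and differs from it, since otherwise the curves could be made disjoint. So the axis of $\gamma$ crosses one of the lines. By Kerckhoff's theorem \cite{Kerckhoff}, applied in a torsion-free subgroup of finite index, the length of a closed geodesic crossing the support of an earthquake is a strictly convex function of time.
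\end{proof}

\section{Characters with period maps}

Let $W\subset X$ be an irreducible subvariety of dimension $k$ which contains a regular point. Let $W^\circ$ consist of the smooth points $x$ of $W$ which are regular and satisfy $x(c)^2\ne4$ for each puncture $c$ at which $x(c)^2-4$ does not vanish identically on $W$. It is a dense Zariski open subset, and $(\psi W)^\circ=\psi W^\circ$ for $\psi\in\Mod$. The set $W^\circ(\R)$ is empty or a real-analytic manifold of dimension $k$ with finitely many components.

\begin{prop}\label{prop: locus}
\begin{itemize}
\item[(i)] For $x\in W^\circ(\R)$, the set $\{C:x\in\Hg(C)\}$ is a closed complex analytic subset of $\TT$.
\item[(ii)] For $C\in\TT$, the set $\Hg(C)\cap W^\circ(\R)$ is a closed real-analytic subset of $W^\circ(\R)$.
\item[(iii)] For every compact semialgebraic $K\subset W^\circ(\R)$, the set $\{(p,x)\in\Sec\times K:x\in\Hg(C_p)\}$ is definable.
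\end{itemize}
\end{prop}

\begin{proof}
Part (iii) is proved in the appendix. For the rest, we may work over a small ball $Y\subset W^\circ(\R)$ which lifts to a real-analytic family $\rho_y:\Pi\to\SL(2,\R)$. We have $y\in\Hg(C)$ exactly when $\rho_y$, or its conjugate by $\operatorname{diag}(1,-1)$, has a period map. So it suffices to study
$$\mathcal P=\{(C,y)\in\TT\times Y:\rho_y\text{ has a period map on }C\}.$$

Suppose $(C_j,y_j)\in\mathcal P$ converge to $(C,y)$, with period maps $f_j$. Identify the universal covers with $\HH$ so that the deck groups converge. Each generator of $\Pi$ moves $f_j(i)$ a bounded distance. A limit of these points in $\partial\HH$ would be fixed by $\rho_y$, so they remain bounded. By Montel's theorem a subsequence of the $f_j$ converges to a period map $f$. Thus $\mathcal P$ is closed. By uniqueness, the whole sequence converges to $f$. The functions $u_j$ of Proposition \ref{prop: section} then converge on a circle around each puncture, and so also inside it. Hence the corresponding sections converge uniformly on the compact curves.

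Now fix $b_0=(C_0,y_0)\in\mathcal P$, with section $s_0$. Extend $\rho_y$ holomorphically to complex $y$ near $y_0$. The matrices $A_c$ extend holomorphically too. At an elliptic puncture this is because $\alpha\notin\Z$. At a parabolic puncture it is because $\pm\rho_y(c)$ is unipotent for all $y$, by the definition of $W^\circ$. We get a holomorphic family of ruled surfaces over a complex neighborhood $B$ of $b_0$.

The normal bundle of $s_0$ has negative degree and so has no sections. Therefore the relative Douady space of the family \cite{Pourcin} is unramified over $B$ at $s_0$. After shrinking $B$, a neighborhood of $s_0$ in it embeds as a closed analytic subspace $B'\subset B$, and parametrizes a continuous family of sections $s_b$, $b\in B'$.

By the convergence proved above, all points of $\mathcal P$ near $b_0$ lie in $B'$. Conversely, let $b=(C,y)\in B'$ be near $b_0$, with $y$ real. The equivariant map $\til C\to\PP^1$ defined by $s_b$ has one of the forms in Proposition \ref{prop: section}(i) near each puncture, with $u$ uniformly bounded. So it takes values in $\HH$ on a fixed neighborhood of the punctures. On the compact remainder it does so by continuity. Thus, near $b_0$, the set $\mathcal P$ consists of the points of $B'$ with $y$ real. This proves (i) and (ii).
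\end{proof}

For a union $U$ of components of $W^\circ(\R)$, put
$$Z_U=\{C\in\TT:U\subset\Hg(C)\}.$$

\begin{cor}\label{cor: Z}
The set $Z_U$ is closed and complex analytic. Only finitely many of its irreducible components meet $\mu(\Sec)$, and their preimages in $\Sec$ are definable.
\end{cor}

\begin{proof}
By (i), $Z_U$ is an intersection of closed analytic sets. Let $K$ be a union of small closed balls, one in each component of $U$. By (ii), $C\in Z_U$ if and only if $K\subset\Hg(C)$. So $\mu^{-1}(Z_U)$ is definable by (iii). Now apply (D3), recalling that $\mu$ is a local biholomorphism.
\end{proof}

\section{Distribution of Galois conjugates}\label{sec: galois}

For $x\in X(\bar\Q)$ and $E\subset X(\C)$, we measure the conjugates of $x$ outside $E$ by
$$e(x,E)=\int_{X(\C)\sm E}(1+\log\|y\|)\,d\nu_x(y).$$
Since $\Mod$ acts by polynomial maps,
\begin{equation}\label{eq: e invariant}
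e(\psi x,\psi E)\le\kappa_\psi\, e(x,E).
\end{equation}
A sequence $(p_j,x_j)$, with $p_j\in\Sec$ and $x_j$ an integral Fuchsian point, is {\em admissible} if $e(x_j,\Hg(C_{p_j}))\to0$. We do not require that $x_j$ come from an orbifold structure on $C_{p_j}$. The aim of this section is:

\begin{thm}\label{thm: open}
Let $(p_j,x_j)$ be admissible, with $x_j$ generic in a variety $W$ of dimension $k\ge1$. After passing to a subsequence, there is a union $U$ of components of $W^\circ(\R)$ such that $e(x_j,U)\to0$ and $C_{p_j}\in Z_U$ for all $j$.
\end{thm}

We write $\nu_j=\nu_{x_j}$. The two lemmas below are under the hypotheses of the theorem.

\begin{lem}\label{lem: UI}
Along a subsequence, $\log\|y\|$ is uniformly integrable for the measures $\nu_j$.
\end{lem}

\begin{proof}
We may assume that the $p_j$ lie in one sector, and that each $\im\tau_i$ either stays bounded or tends to infinity. Admissibility takes care of the conjugates outside $\Hg(C_{p_j})$. By Proposition \ref{prop: size}, it remains to show that $\log^+(1/|y(\delta)^2-4|)$ is uniformly integrable when $\delta=\delta_i$ and $\im\tau_i\to\infty$.

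Let $\lambda_j=\lambda_\delta(x_j)$. It is an algebraic unit, and not a root of unity because $x_j(\delta)^2>4$. By \eqref{eq: schwarz}, \eqref{eq: height} and admissibility, $\hgt(\lambda_j)\to0$. Put $\phi(\lambda)=\log|\lambda-\lambda^{-1}|$ and $\phi_R=\max(\phi,-R)$. The mean of $\phi$ over the conjugates of $\lambda_j$ is non-negative, since $\lambda_j-\lambda_j^{-1}$ is a non-zero algebraic integer. The function $\phi_R$ is continuous on $\C^*$ and is $O(1+|\log|\lambda||)$. By (H1) and $\hgt(\lambda_j)\to0$, its mean tends to its integral $I_R$ over the unit circle. So the upper limit of the means of $\phi_R-\phi=(-\phi-R)^+$ is at most $I_R$.

As $R\to\infty$, $I_R$ tends to the integral of $\phi$ over the circle, which is $0$ by Jensen's formula. Since $y(\delta)^2-4=(\lambda-\lambda^{-1})^2$, this is the required uniform integrability.
\end{proof}

In particular $H=\sup_j\int\log\|y\|\,d\nu_j$ is finite. Passing to a further subsequence, we may assume that $\nu_j$ converges weakly to a probability measure $\nu$ on $W(\C)$.

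\begin{lem}\label{lem: null}
The measure $\nu$ vanishes on every proper subvariety of $W$, and on every real-analytic submanifold of $\C^m$ of real dimension less than $k$.
\end{lem}

\begin{proof}
Let $Q$ be an integer polynomial of degree at most $D$ which does not vanish on $W$, and let $|Q|$ be the sum of the absolute values of its coefficients. For large $j$, $Q(x_j)$ is a non-zero algebraic integer, so $\int\log|Q(y)|\,d\nu_j\ge0$. Also $|Q(y)|\le|Q|\,\|y\|^D$. Hence for all $L>0$,
\begin{equation}\label{eq: liouville}
L\cdot\nu\{y:|Q(y)|<e^{-L}\}\le\log|Q|+DH .
\end{equation}
Letting $L\to\infty$ proves the first assertion.

A submanifold as in the second assertion is covered by countably many sets $\Sigma=F(\frac14\mathbb D)$, where $\mathbb D$ is the unit polydisc in $\C^{k-1}$ and $F:\mathbb D\to\C^m$ is bounded and holomorphic. Fix such an $F$ and a number $A>0$, and let $D$ be large.

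There are at least $cD^k$ monomials of degree at most $D$ which are linearly independent on $W$, where $c>0$ depends only on $W$. Their combinations with integer coefficients in $[0,e^D]$ number at least $\exp(cD^{k+1})$. For each combination $Q$, the Taylor coefficients of $Q\circ F$ are at most $e^{\kappa D}$, by Cauchy's estimate. Put $J=\lceil2(A+\kappa+1)D\rceil$. There are at most $J^{k-1}$ coefficients of order less than $J$. Up to an error of $e^{-(A+1)D}$ in each, there are only $\exp(O(D^k))$ possibilities for their values.

Subtracting two combinations, we find $Q$, non-zero on $W$, with $|Q|\le e^{2D}$ and with these coefficients at most $e^{-(A+1)D}$. On $\Sigma$ we get
$$|Q(y)|\le J^{k-1}e^{-(A+1)D}+2^{k}e^{\kappa D}2^{-J}<e^{-AD}.$$
By \eqref{eq: liouville}, $\nu(\Sigma)\le(2+H)/A$. Since $A$ is arbitrary, $\nu(\Sigma)=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: open}]
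Passing to a subsequence, we may assume that the union $U$ of the components of $W^\circ(\R)$ contained in $\Hg(C_{p_j})$ does not depend on $j$. Then $C_{p_j}\in Z_U$. By admissibility $\nu_j(W(\R))\to1$. So $\nu$ is carried by $W(\R)$, and hence by $W^\circ(\R)$, by Lemma \ref{lem: null}.

Let $K$ be a small closed ball in a component of $W^\circ(\R)$ outside $U$. By Proposition \ref{prop: locus}, the sets $K_j=K\cap\Hg(C_{p_j})$ are compact, have dimension less than $k$, and belong to one definable family. Along a subsequence they converge in the Hausdorff sense to a set $K_\infty$, possibly empty. By (D2), (D1) and Lemma \ref{lem: null}, $\nu(K_\infty)=0$. A point in the relative interior of $K$ and outside $K_\infty$ has a neighborhood in $W(\C)$ which misses $\Hg(C_{p_j})$ for infinitely many $j$. By admissibility, this neighborhood is $\nu$-null. So the relative interior of $K$ is $\nu$-null, and therefore $\nu(U)=1$.

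As $U$ is open in $W(\R)$ and $\nu_j(W(\R))\to1$, it follows that $\nu_j(U)\to1$. Lemma \ref{lem: UI} now gives $e(x_j,U)\to0$.
\end{proof}

\section{Projectivity of the Zariski closure}\label{sec: proof}

In this section we prove Theorem \ref{thm: main}. We say that $(W,U,Z)$ is a {\em bad triple} if:
\begin{itemize}
\item $W\subset X$ is irreducible of positive dimension, $U$ is a union of components of $W^\circ(\R)$, and there is a generic sequence of integral Fuchsian points $x_j\in W$ with $e(x_j,U)\to0$;
\item $Z$ is an irreducible component of $Z_U$, and the Zariski closure of its image in $\MM$ is not projective.
\end{itemize}
We will see that a failure of the theorem produces a bad triple, and that bad triples do not exist.

\begin{lem}\label{lem: triple}
Let $(p_j,x_j)$ be admissible. Suppose that $x_j$ is generic in a variety $W$ of positive dimension, and that the images of the $C_{p_j}$ are generic in a closed subvariety $V\subset\MM$ which is not projective. Then $W$ belongs to a bad triple.
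\end{lem}

\begin{proof}
Take $U$ from Theorem \ref{thm: open}. By Corollary \ref{cor: Z}, some irreducible component $Z$ of $Z_U$ contains infinitely many of the $C_{p_j}$. The Zariski closure of its image contains $V$, so it is not projective.
\end{proof}

\begin{prop}\label{prop: algebraic}
Let $(W,U,Z)$ be a bad triple with $\dim W$ as large as possible. Then the $\Mod$-translates of $Z$ form a locally finite family, and the image of $Z$ in $\MM$ is Zariski closed.
\end{prop}

\begin{proof}
Let $V$ be the Zariski closure of the image of $Z$. Since $Z$ is irreducible, so is $V$, and every non-empty open subset of a translate of $Z$ has Zariski dense image in $V$. Let $\Psi$ be the set of $\psi\in\Mod$ for which $\psi Z$ meets $\mu(\Sec)$.

We claim that there are only finitely many varieties $\psi W$ with $\psi\in\Psi$. Suppose instead that $W_i=\psi_iW$ are distinct, with $\psi_i\in\Psi$. Let $W'$ be a minimal closed subset of $X$ containing infinitely many of them, and discard the others. Then $W'$ is irreducible, $\dim W'>\dim W$, and each proper closed subset of $W'$ contains only finitely many $W_i$. List the proper closed subsets of $W'$ as $Y_1,Y_2,\dots$; they are countable in number, being defined over $\Q$.

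By Lemma \ref{lem: generic} there are $p_i\in\Sec$ with $C_{p_i}\in\psi_iZ$, whose images are generic in $V$. Then $\psi_iU\subset\Hg(C_{p_i})$. Put $x_i'=\psi_ix_{j(i)}$. Using \eqref{eq: e invariant}, choose $j(i)$ so large that $e(x_i',\psi_iU)<1/i$, and that $x'_i$ avoids each $Y_l$ with $l\le i$ which does not contain $W_i$. Then $(p_i,x_i')$ is admissible and $x_i'$ is generic in $W'$. By Lemma \ref{lem: triple}, $W'$ belongs to a bad triple. This contradicts maximality and proves the claim.

For each variety $\psi W$ there are finitely many possibilities for $\psi U$, and $\psi Z$ is an irreducible component of $Z_{\psi U}$. By Corollary \ref{cor: Z}, only finitely many translates of $Z$ meet $\mu(\Sec)$, and their preimages in $\Sec$ are definable. Since the translates of $\mu(\Sec)$ form an open cover of $\TT$, the translates of $Z$ are locally finite. Their union $\hat Z$ is thus a closed $\Mod$-invariant analytic set, and its image in $\MM$ is closed and analytic. This image is also the image of $\mu^{-1}(\hat Z)$, so it is definable. By (D4) it is algebraic.
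\end{proof}

Say that a simple curve is {\em pinched along} $Z\subset\TT$ if the infimum over $Z$ of its hyperbolic length is $0$.

\begin{prop}\label{prop: pinch}
In the situation of Proposition \ref{prop: algebraic}, there are $\varphi$, $\beta_1,\dots,\beta_r$ and $\gamma$ as in Proposition \ref{prop: convex} such that all the curves $\beta_i$ and $\varphi^l\gamma$, $l\in\Z$, are pinched along $Z$.
\end{prop}

\begin{proof}
The image of $Z$ is a closed subvariety of $\MM$ which is not projective. So it contains an irreducible curve whose closure meets $\bar\MM\sm\MM$. After a finite base change we get a family of smooth $n$-pointed curves over a smooth affine curve $B$, which extends to a singular stable curve at some puncture of $B$. The classifying map $\til B\to\TT$ takes values in the locally finite union of the translates of $Z$, and hence in one of them. Changing the marking, we may assume it takes values in $Z$. Let $G\subset\Mod$ be the monodromy group.

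The monodromy around the chosen puncture is a product $\varphi$ of positive powers of the twists in the vanishing cycles $\beta_1,\dots,\beta_r$. These curves are pinched along the image of $\til B$. That image is $G$-invariant, so every curve in the $G$-orbit of a $\beta_i$ is pinched along $Z$.

By Shiga's theorem \cite{Shiga}, the monodromy group of a non-isotrivial holomorphic family over a Riemann surface of finite type preserves no non-empty system of disjoint simple curves. So two curves in these orbits cross. Applying an element of $G$, we may take one of them to be a $\beta_i$. Let $\gamma$ be the other.
\end{proof}

The last step is the one which separates Fuchsian groups from examples such as those of \cite{LL}.

\begin{prop}\label{prop: small}
Let $\varphi$, $\beta_i$ and $\gamma$ be as in Proposition \ref{prop: convex}. There is no sequence of integral Fuchsian points $x_j$ such that $\hgt(\lambda_\beta(x_j))\to0$ for each $\beta$ among the curves $\beta_i$ and $\varphi^l\gamma$.
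\end{prop}

\begin{proof}
For an integral Fuchsian point $x$, write $\xi_i=\lambda_{\beta_i}(x)$ and $\eta_l=\lambda_{\varphi^l\gamma}(x)$. Let $q$ be the number of crossings of $\gamma$ with $\bigcup\beta_i$. Then $\varphi^l\gamma$ is represented by a word $g_1b_1^l\cdots g_qb_q^l$, where the $g$'s and $b$'s do not depend on $l$ and each $b$ is conjugate to a power of some $\beta_i$. Diagonalizing the $b$'s, we see that $x(\varphi^l\gamma)$ is a linear combination, with coefficients independent of $l$, of the $l$th powers of $R=2^q$ fixed Laurent monomials in $\xi=(\xi_1,\dots,\xi_r)$. Hence
\begin{equation}\label{eq: recurrence}
\eta_{l+R}+\eta_{l+R}^{-1}+\sum_{s=0}^{R-1}P_s(\xi)\,(\eta_{l+s}+\eta_{l+s}^{-1})=0,
\end{equation}
where the $P_s$ are integer Laurent polynomials which depend on neither $x$ nor $l$. Let $\Omega$ be the finite set of monomials occurring in them.

Suppose that a sequence $x_j$ exists, and fix $l$. Along a subsequence, the points $(\xi,\eta_l,\dots,\eta_{l+R})$ are generic in an irreducible $\bar\Q$-subvariety of a torus. By (H2) it is a torsion translate of a subtorus, and \eqref{eq: recurrence} holds identically on it. Distinct characters of the subtorus are linearly independent. So on this subvariety, $\eta_{l+R}$ equals a root of unity times one of the other monomials of \eqref{eq: recurrence}. That monomial is not $\eta_{l+R}^{-1}$, since $|\eta_{l+R}|>1$. Writing $\ell(l)=\log|\eta_l|$, we obtain
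\begin{equation}\label{eq: relation}
\ell(l+R)\pm\ell(l+s)=\log|\omega(\xi)|
\end{equation}
for some sign, some $0\le s<R$ and some $\omega\in\Omega$.

Passing to subsequences finitely many times, we find a single point $x_j$ at which a relation \eqref{eq: relation} holds for each of $3R\,\#\Omega+1$ values of $l$. But $\ell$ is strictly convex by Proposition \ref{prop: convex}. For fixed $s$ and $\omega$, the left side of \eqref{eq: relation} is strictly increasing in $l$ if the sign is $-$, and strictly convex if it is $+$. This allows at most one and two solutions respectively, and so at most $3R\,\#\Omega$ values of $l$ in all, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: main}]
Suppose that the Zariski closure of $\ME(h,n)$ has an irreducible component $V$ which is not projective. By Lemma \ref{lem: generic} there are groups $\Gamma_j$ with modular embeddings such that $C_{\Gamma_j}$ is generic in $V$. Mark $C_{\Gamma_j}$ so that it equals $C_{p_j}$ with $p_j\in\Sec$, and let $x_j$ be a corresponding integral Fuchsian point. Then $e(x_j,\Hg(C_{p_j}))=0$, so the sequence is admissible. The character $x_j$ determines $\Gamma_j$ up to conjugacy in $\PGL(2,\R)$, and $\dim V\geq1$, so no character occurs infinitely often. Hence a subsequence of the $x_j$ is generic in a variety of positive dimension. By Lemma \ref{lem: triple}, a bad triple exists.

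Choose one, $(W,U,Z)$, with $\dim W$ maximal, and now let $x_j$ be the sequence in its definition. Let $\beta$ be one of the curves provided by Proposition \ref{prop: pinch}. Every $y\in U$ has a period map on every $C\in Z$, and $\beta$ is pinched along $Z$. By the Schwarz lemma, $|\lambda_\beta(y)|=1$ for $y\in U$. So \eqref{eq: height} gives
$$\hgt(\lambda_\beta(x_j))\le\kappa_\beta\,e(x_j,U)\to0 .$$
This contradicts Proposition \ref{prop: small}.
\end{proof}

\section{Restrictions on Veech groups}

\begin{proof}[Proof of Theorem \ref{thm: finite}]
By Proposition \ref{prop: veech}, the curves in question lie in $\ME(h,n)$. For $n\ge1$ the forgetful map $\MM_{h,n+1}\to\MM_{h,n}$ is affine, and so are $\MM_{0,3}$ and $\MM_{1,1}$. Thus $\MM_{h,n}$ is affine for $h\le1$, and its projective subvarieties are finite. Apply Theorem \ref{thm: main}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: systole}]
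The area of $\HH/\Gamma$ is at least $2\pi(2h-2+n/2)$, so only finitely many types occur. By Proposition \ref{prop: veech} and Theorem \ref{thm: main}, the curves $C_\Gamma$ lie in compact subsets of finitely many moduli spaces. So there is a uniform upper bound on the modulus of an embedded annulus in $C_\Gamma$ whose core is essential and non-peripheral.

Let $g\in\Gamma$ be a primitive hyperbolic element with small translation length $\ell$. Let $A$ be the set of points, strictly on one side of its axis, which $g$ moves by less than the Margulis constant. By the Margulis lemma, an element of $\Gamma$ taking a point of $A$ into $A$ preserves the axis. It also preserves the side, so it is a power of $g$. Hence $A/\langle g\rangle$ is an annulus embedded in $C_\Gamma$. Its core is essential and non-peripheral because $g$ is hyperbolic, and its modulus tends to infinity as $\ell\to0$. So $\ell$ is bounded below.
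\end{proof}

\begin{proof}[Proof of Corollary \ref{cor: misc}]
(i) The affine map $\MM_{h,n}\to\MM_{h,1}$ is finite on projective subvarieties, and $\MM_{h,1}\to\MM_h$ has one-dimensional fibres. By Diaz's theorem \cite{Diaz}, a projective subvariety of $\MM_h$ has dimension at most $h-2$.

(ii) A non-uniform lattice with $h\ge2$ has co-area at least $6\pi$, and a given area is attained by only finitely many signatures. Apply Theorem \ref{thm: finite}.

(iii) If parabolic elements generate $\Gamma$, the compactification of $\HH/\Gamma$ is simply connected, so $h=0$. Then $\Gamma$ is free of rank $n-1\le r$. Apply Theorem \ref{thm: finite}.
\end{proof}

\appendix
\section{Definability of period maps}

We prove Proposition \ref{prop: locus}(iii). Flat bundles do not depend analytically on $t$ at $t=0$. We show that, up to a twist by a line bundle, they are pulled back by a definable map from a family of coherent sheaves which does. The model at a node is the one used by Faltings \cite{Faltings}.

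By compactness it suffices to treat one sector and a small closed ball $Y\subset W^\circ(\R)$ with a real-analytic lift $\rho_y:\Pi\to\SL(2,\R)$. As before, we need only show that
$$\mathcal P=\{(\tau,s,y):\rho_y\text{ has a period map on }C_{(\tau,s)}\}$$
is definable. We may assume that each $\rho_y(c)$ is of one of the two kinds in Proposition \ref{prop: section}(i), since the kind is constant on $Y$ and otherwise $\mathcal P$ is empty. Then $\rho_y$ and the matrices $A_c(y)$ extend holomorphically to a complex neighborhood $Y_\C$ of $Y$. We proceed in three steps.

\medskip
{\em Step 1: the gluing parameters.} At the centre of $Y$, choose the sign so that $\pm\rho_y(\delta_i)$ has non-negative trace, and take the principal logarithm. For $Y$ small this gives traceless holomorphic matrices $A_i(y)$, and $\epsilon_i\in\{0,\frac12\}$, with
$$\exp(2\pi i(A_i+\epsilon_i))=\rho_y(\delta_i).$$
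The eigenvalues $\pm\theta_i$ of $A_i$ satisfy $|\re\theta_i|<1/3$. For real $y$ they are real or purely imaginary. By \eqref{eq: schwarz}, $\mathcal P$ lies in the definable set
$$\mathcal R=\{(\tau,s,y):y\in Y,\ |\im\theta_i|\,\im\tau_i\le1/4\text{ for all }i\}.$$

We have $e^{\zeta A_i}=\cosh(\theta_i\zeta)+\theta_i^{-1}\sinh(\theta_i\zeta)A_i$, read as $1+\zeta A_i$ when $\theta_i=0$. So this matrix is definable on any definable set where $\im(\theta_i\zeta)$ is bounded. Over $\mathcal R$ this applies to $\zeta=2\pi i\tau_i$. It also applies to $\zeta=\log z_i$, for $z_i$ in the neck and $0\le\arg z_i\le2\pi$. The matrices $z^{A_c}$ at the punctures are definable for $0\le\arg z\le2\pi$ as well, because $A_c$ has real eigenvalues. Put
\begin{equation}\label{eq: PQ}
P_i=\exp\big(2\pi i\tau_i(\tfrac12-A_i)\big),\qquad Q_i=\exp\big(2\pi i\tau_i(\tfrac12+A_i)\big).
\end{equation}
These are definable on $\mathcal R$. They are bounded there, since $|\re\theta_i|<1/3$ and $|\re\tau_i|<1$. They satisfy $P_iQ_i=Q_iP_i=t_i$.

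\medskip
{\em Step 2: an analytic family of sheaves.} Let $B$ be the reduced analytic space of all $(t,s,y,P,Q)$, where $(t,s)\in\Delta$ with $|t_i|<1/4$, $y\in Y_\C$, and $P_i,Q_i$ are any $2\times2$ matrices with $P_iQ_i=Q_iP_i=t_i$. Formula \eqref{eq: PQ} gives a definable map $\mathcal R\to B$ with relatively compact image. We define a coherent sheaf $\EE$ on the family $\mathcal C\times_\Delta B$.

Remove the marked points and the sets $|z_i|,|w_i|\le1/2$. What remains is topologically a product with a subsurface of $S$, and on it we take the flat bundle of $\rho_y$. Its sections are multivalued vector functions $v$. We extend it over each marked point by the frame $z^{A_c+\epsilon_c}$, where $\epsilon_c\in\{0,\frac12\}$ accounts for the sign.

Consider a neck, dropping the index $i$. On $1/2<|z|<1$ write $v=z^{A+\epsilon}a$, and on $1/2<|w|<1$ write $v=w^{-A+\epsilon}b$. Then $a$ and $b$ are single-valued. Here the flat frames on the two sides are matched along the fixed arc of $S$ which, in $C_{(\tau,s)}$, crosses the neck with $\log z+\log w=2\pi i\tau$. On the neck, let $\EE$ be the subsheaf of $\mathcal O^2\oplus\mathcal O^2$ generated by the pairs
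$$(a,b)=(ze,\,Qe)\quad\text{and}\quad(a,b)=(Pe,\,we),\qquad e\in\C^2 .$$
It is coherent. Where $z\neq0$ it is the graph $b=z^{-1}Qa$, and where $w\ne0$ it is the graph $a=w^{-1}Pb$. We glue it to the flat bundle by $a$ on the first annulus and by $b$ on the second.

The sheaf $\EE$ is locally free of rank two along the smooth fibres. At the parameter \eqref{eq: PQ}, $b$ is a scalar multiple of $e^{2\pi i\tau A}a$, so $z^Aa$ and $w^{-A}b$ define the same point of $\PP^1$. Therefore the projectivization of $\EE$ on this fibre is the ruled surface of Proposition \ref{prop: section}.

\medskip
{\em Step 3: a first-order condition.} Embed $\mathcal C$ over $\Delta$ in a projective space, by a high power of the relative logarithmic dualizing sheaf. By the theorem of Grauert and Remmert \cite{GR}, locally on $B$ some twist $\EE(d)$ is generated by finitely many sections $e_1,\dots,e_l$. The image of $\mathcal R$ is covered by finitely many semianalytic sets, each relatively compact in an open set on which such sections exist. We work over one of them. The degree of $\EE(d)$ on smooth fibres is locally constant. It is therefore bounded, since the locus of smooth fibres in our set has finitely many components.

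Suppose $(\tau,s,y)\in\mathcal P$, and let $L\subset\EE(d)$ be the line subbundle on the fibre defined by the period map. By Proposition \ref{prop: section}(ii), $\deg(\EE(d)/L)<\deg L$, so $\deg(\EE(d)/L)$ is bounded above. Choose two generators, say $e_1$ and $e_2$, which are generically independent on the fibre. Either one of them lies in $L$, or the ratio of their images in $\EE(d)/L$ is a rational function of bounded degree. By Riemann--Roch and projective normality, such a function is a ratio $-F_2/F_1$ of two forms whose degree $d'$ depends only on the bound. In either case the following holds.
\begin{itemize}
\item[$(*)$] There are forms $F_1,\dots,F_l$ of degree $d'$ such that $\sum F_je_j$ is not identically zero on $C_{(\tau,s)}$, and its flat projective coordinate lies in the closed upper half-plane in $\PP^1$ wherever it does not vanish.
\end{itemize}

Conversely, a section as in $(*)$ defines an equivariant holomorphic map from the universal cover to the closed upper half-plane. This map is non-constant because $\rho_y$ is irreducible. Hence it is open, and takes values in $\HH$. Thus $\mathcal P$ is the subset of $\mathcal R$ on which $(*)$ holds.

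Finally, $(*)$ is a definable condition. The $F_j$ range over a fixed finite-dimensional space. In finitely many relatively compact charts, the components of the $e_j$ are restricted analytic functions. Flat coordinates are obtained from these components by applying $z_i^{A_i}$ in a neck and $z^{A_c}$ near a puncture. Since $\rho_y$ preserves $\HH$, we may use the branches with argument in $[0,2\pi]$, which are definable by Step 1. \qed

\begin{thebibliography}{99}

\bibitem{ACG} E. Arbarello, M. Cornalba and P. Griffiths, {\em Geometry of algebraic curves II}, Springer, 2011.

\bibitem{BKT} B. Bakker, B. Klingler and J. Tsimerman, {\em Tame topology of arithmetic quotients and algebraicity of Hodge loci}, J. Amer. Math. Soc. 33 (2020).

\bibitem{BL} G. Baldi and Y. H. J. Lam, {\em Murphy's law in non-abelian Hodge theory}, arXiv:2608.02875.

\bibitem{BCDT} M. Belolipetsky, G. Cosac, C. D\'oria and G. Teixeira Paula, {\em Geometry and arithmetic of semi-arithmetic Fuchsian groups}, J. London Math. Soc. (2025).

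\bibitem{Bilu} Yu. Bilu, {\em Limit distribution of small points on algebraic tori}, Duke Math. J. 89 (1997).

\bibitem{BP} E. Bombieri and J. Pila, {\em The number of integral points on arcs and ovals}, Duke Math. J. 59 (1989).

\bibitem{BM} I. Bouw and M. M\"oller, {\em Teichm\"uller curves, triangle groups, and Lyapunov exponents}, Ann. of Math. 172 (2010).

\bibitem{CW} P. Cohen and J. Wolfart, {\em Modular embeddings for some non-arithmetic Fuchsian groups}, Acta Arith. 56 (1990).

\bibitem{CS} M. Culler and P. Shalen, {\em Varieties of group representations and splittings of 3-manifolds}, Ann. of Math. 117 (1983).

\bibitem{Deligne} P. Deligne, {\em Un th\'eor\`eme de finitude pour la monodromie}, in Discrete groups in geometry and analysis, Birkh\"auser, 1987.

\bibitem{Diaz} S. Diaz, {\em A bound on the dimensions of complete subvarieties of $\MM_g$}, Duke Math. J. 51 (1984).

\bibitem{vdD} L. van den Dries, {\em Limit sets in o-minimal structures}, in O-minimal structures (Lisbon 2003), Cuvillier, 2005.

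\bibitem{DM} L. van den Dries and C. Miller, {\em On the real exponential field with restricted analytic functions}, Israel J. Math. 85 (1994).

\bibitem{EM} J. Ellenberg and D. B. McReynolds, {\em Arithmetic Veech sublattices of $\SL(2,\Z)$}, Duke Math. J. 161 (2012).

\bibitem{ET} P. Engel and S. Tayou, {\em On the non-abelian Hodge locus I}, arXiv:2305.00943.

\bibitem{Faltings} G. Faltings, {\em Moduli-stacks for bundles on semistable curves}, Math. Ann. 304 (1996).

\bibitem{GR} H. Grauert and R. Remmert, {\em Bilder und Urbilder analytischer Garben}, Ann. of Math. 68 (1958).

\bibitem{Kerckhoff} S. Kerckhoff, {\em The Nielsen realization problem}, Ann. of Math. 117 (1983).

\bibitem{LL} Y. H. J. Lam and D. Litt, {\em Geometric local systems on the projective line minus four points}, Compos. Math. (2025).

\bibitem{LS} J.-M. Lion and P. Speissegger, {\em A geometric proof of the definability of Hausdorff limits}, Selecta Math. 10 (2004).

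\bibitem{McHilbert} C. McMullen, {\em Billiards and Teichm\"uller curves on Hilbert modular surfaces}, J. Amer. Math. Soc. 16 (2003).

\bibitem{McRigid} C. McMullen, {\em Rigidity of Teichm\"uller curves}, Math. Res. Lett. 16 (2009).

\bibitem{Moller} M. M\"oller, {\em Variations of Hodge structures of a Teichm\"uller curve}, J. Amer. Math. Soc. 19 (2006).

\bibitem{MZ} M. M\"oller and D. Zagier, {\em Modular embeddings of Teichm\"uller curves, derivatives of modular forms, and generalized accessory parameters}, Compos. Math. 152 (2016).

\bibitem{PS} Y. Peterzil and S. Starchenko, {\em Complex analytic geometry and analytic-geometric categories}, J. Reine Angew. Math. 626 (2009).

\bibitem{Pourcin} G. Pourcin, {\em Th\'eor\`eme de Douady au-dessus de $S$}, Ann. Scuola Norm. Sup. Pisa 23 (1969).

\bibitem{Shiga} H. Shiga, {\em On monodromies of holomorphic families of Riemann surfaces and modular transformations}, Math. Proc. Cambridge Philos. Soc. 122 (1997).

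\bibitem{Simpson} C. Simpson, {\em The Hodge filtration on nonabelian cohomology}, Proc. Sympos. Pure Math. 62, Part 2 (1997).

\bibitem{SW} J. Smillie and B. Weiss, {\em Finiteness results for flat surfaces: large cusps and short geodesics}, Comment. Math. Helv. 85 (2010), 313--336.

\bibitem{Thurston} W. Thurston, {\em The geometry and topology of three-manifolds}, Princeton lecture notes.

\bibitem{Veech} W. Veech, {\em Teichm\"uller curves in moduli space, Eisenstein series and an application to triangular billiards}, Invent. Math. 97 (1989).

\bibitem{Zhang} S. Zhang, {\em Positive line bundles on arithmetic varieties}, J. Amer. Math. Soc. 8 (1995).

\end{thebibliography}

\end{document}
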